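# Polynomial growth of Sobolev norms for the defocusing cubic Schrödinger equation on 𝕋² with a small convolution potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $1<s<2$ we construct solutions of the defocusing cubic Schrödinger equation on $\mathbb T^2$, with an arbitrarily small time-independent Hölder convolution potential, such that $\|u(t)\|_{H^s}\asymp t^{s-1}$ as $t\to\infty$. This occurs for a dense set of potentials and for arbitrarily small data. Thus the subpolynomial bound conjectured by Bourgain fails in this class of equations. For $3/2\le s<2$ the exponent $s-1$ is the largest possible.

## 1. Introduction

On $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$, with normalized measure, consider
$$i\partial_tu=-\Delta u+V*u+|u|^2u. \tag{1}$$
For $0\le\beta<1$, let $\mathcal A^\beta$ be the space of real even functions with $\sum\langle n\rangle^\beta|V_n|<\infty$. It embeds in $C^\beta\cap H^\beta$. For such $V$, equation (1) is globally well posed in $H^s$, $s\ge1$, and conservation of mass and energy bounds the $H^1$ norm.

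Bourgain [3] asked whether higher Sobolev norms can be unbounded, and how fast they can grow. For $V=0$ he conjectured that $\|u(t)\|_{H^s}=O(t^\varepsilon)$ for every $\varepsilon>0$ [3, (5.10)].

### Previous results

- The known upper bounds are polynomial [2, 4, 5, 6]. To my knowledge, the best exponent is $s-1+\varepsilon$.
- Arbitrarily large finite growth for $V=0$ is due to Colliander, Keel, Staffilani, Takaoka and Tao [7], with time estimates by Guardia and Kaloshin [8]. Guardia [9] extended it to every $V\in H^\beta$, $\beta>0$, with real Fourier coefficients; see also Giuliani [10].
- Unbounded orbits were found by Hani [11] for modified nonlinearities, and by Hani, Pausader, Tzvetkov and Visciglia [12] on $\mathbb R\times\mathbb T^2$.
- Chen [13] recently constructed unbounded orbits of (1) with $V=0$ for every $s>1$. The best rate obtained there, for $s>2$, is $\log\|u(t)\|_{H^s}\asymp\sqrt{\log t/\log\log t}$, which is subpolynomial.

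Faster growth is known for the nondispersive half-wave equation [14]. To my knowledge, no solution of (1) growing like a power of $t$ was known, for any potential.

### Results

**Theorem 1.** Let $1<s<2$. There is $\beta=\beta(s)>0$ such that, for every small $m>0$, there is a potential $V$ with $\|V\|_{\mathcal A^\beta}\le C_sm$ and the following property. For every small $\varepsilon>0$, equation (1) has a solution $u\in C([0,\infty);H^s)$ with $\|u(0)-\sqrt m\|_{H^s}\le C\varepsilon$ and
$$C^{-1}\varepsilon(1+\varepsilon t)^{\sigma-1}\le\|u(t)\|_{\dot H^\sigma}\le C\varepsilon(1+\varepsilon t)^{\sigma-1}\qquad(t\ge0,\ 1\le\sigma\le s).$$
Here $C$ depends only on $s$ and $m$.

Say that $V$ has property $(P_s)$ if every neighbourhood of $0$ in $H^s$ contains a datum whose solution satisfies $\|u(t)\|_{H^s}\asymp t^{s-1}$ for $t\geq 1$.

**Corollary 2.** For each $s\in(1,2)$, the potentials with property $(P_s)$ are dense in $\mathcal A^{\beta(s)}$. The potentials having $(P_s)$ for all $s\in(1,2)$ simultaneously are dense in $\mathcal A^0$.

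The method of [2, 4, 5] gives a matching upper bound, which we include for completeness.

**Proposition 3.** If $V\in\mathcal A^0$ and $3/2\le s<2$, every $H^s$ solution of (1) satisfies $\|u(t)\|_{H^s}=O(t^{s-1+\varepsilon})$ for every $\varepsilon>0$.

So for $3/2\le s<2$ the maximal growth exponent in the class (1) is exactly $s-1$. Our potentials are specially constructed, and our data have finite regularity. The conjecture for $V=0$ itself is not decided here. Theorem 1 shows that any proof of it for $1<s<2$ must use a property that arbitrarily small Hölder potentials destroy.

### Method

We perturb a plane wave. Its leading resonances are three-wave interactions $k+l=n$ with $k\perp l$. On the modes $|n|^2=2^j$ they reduce to a version of the dyadic model of Desnyansky–Novikov and Katz–Pavlović [15, 16]. Positive solutions of this model carry their energy to frequency comparable to $t$ at time $t$. The potential makes this chain exactly resonant and detunes its side products. Right-triangle resonances with a background wave, and a forward–backward construction, also appear in [13].

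Our estimate for the other modes resembles the one behind Montalto's upper bounds for linear equations [17]. He conjugates a time-dependent operator to a real Fourier multiplier plus a self-adjoint smoothing remainder. The growth of the $H^s$ norm is then driven only by the $L^2$ norm, with no assumption of periodicity in time. We obtain a similar estimate for the linearization around the cascade, using a normal form in Fourier variables; see (13). We apply it backward from $t=\infty$, where it serves to construct a growing solution.

## 2. The forced dyadic model

For real sequences $(a_j)_{j\ge0}$ put $a_{-1}=0$, $\lambda_j=2^{j/2}$, and $\|a\|_\sigma^2=\sum\lambda_j^{2\sigma}a_j^2$. Define
$$K(a)_j=\kappa_{j-1}a_{j-1}^2-2\kappa_ja_ja_{j+1}.$$
For finitely supported $a$ we have $\sum\lambda_j^2a_jK(a)_j=0$.

**Lemma 4.** There are absolute constants $B\ge1$, $\theta\in(0,\frac12)$ and $\eta\in(0,\frac1{100})$ with the following property. Assume $|\kappa_j-1|\le\eta$. Let $a(t)$, $t\ge1$, be real, continuous and piecewise $C^1$, with finitely many nonzero components on each bounded interval. Suppose that
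$$\dot a=K(a)+F,\qquad a(1)=(1,0,0,\dots),$$
$$\sup_j|F_j(t)|\le\eta t^{-3+\theta},\qquad\int_1^\infty\|F\|_1\,dt\le\eta .$$
Then, for all $t$ and $j$,
$$\big|\|a(t)\|_1-1\big|\le\eta,\qquad-\frac1{4t}\le a_j(t)\le\frac Bt .$$

*Proof.* The first assertion follows from the cancellation above. In particular $|a_j|\le2/\lambda_j$.

Put $\tau=\log t$, $b=ta$ and $f=t^2F$. With a prime denoting $d/d\tau$,
$$b_j'=b_j+\kappa_{j-1}b_{j-1}^2-2\kappa_jb_jb_{j+1}+f_j,\qquad|f_j|\le\eta e^{-(1-\theta)\tau}. \tag{2}$$
We choose first $B$, then $\theta$ and a number $\nu\in(0,\frac14]$, and finally $\eta\le\nu$. Assume that all $b_j\ge-\nu$ for $1\le t\le T$. We will prove $|b_j|\le B$ and $b_j\ge-\nu/2$ there. The lemma then follows by continuity.

**Step 1: the upper bound.** Fix $k$. Set
$$w_j=(2/3)^{|j-k|},\qquad r_j=w_{j+1}/w_j\in\{\tfrac23,\tfrac32\},\qquad\mathcal G=\tfrac12\sum w_j(b_j-8)^2.$$
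Then
$$\mathcal G'=\sum w_j(b_j-8)(b_j+f_j)+\sum w_j\kappa_j\big(-8r_jb_j^2-b_{j+1}p_j\big),$$
where $p_j=(2-r_j)b_j^2-16b_j\ge-128$. Since $b_{j+1}+1\ge0$, the last bracket is at most
$$-8r_jb_j^2+p_j+128(b_{j+1}+1)\le-4b_j^2-16b_j+128(b_{j+1}+1).$$
Using $\frac12\le\kappa_j\le2$ and $|f_j|\le1$, we obtain
$$\mathcal G'\le\sum w_j(-b_j^2+C|b_j|+C)\le C'-\mathcal G$$
with absolute constants. Hence $|b_k|\le B$ for an absolute $B\ge1$.

**Step 2: a small component is only weakly damped.** We claim that there are $\ell\geq1$, $\theta$ and $\nu$, depending only on $B$, with the following property. Suppose $b$ solves the differential equation in (2) on an interval $I$ of length $\ell$, with
$$-\nu\le b_k\le B,\qquad|f_k|\le\nu,\qquad|\kappa_k-1|\le\nu\qquad\text{for all }k.$$
If $|b_j|\le\nu$ on $I$ for some $j$, then
$$\int_I\kappa_jb_{j+1}\,d\tau\le(1-\theta)\ell. \tag{3}$$

Suppose not, and take counterexamples with $\ell=p$ and $\theta=\nu=1/p$, $p\to\infty$. Consider the normalized occupation measures of $(b_{j+1},b_{j+2},\dots)$ on the compact space $[-1,B]^{\mathbb N}$. A subsequence converges to a probability measure on $[0,B]^{\mathbb N}$. Denote its coordinates by $c_1,c_2,\dots$ and its expectation by $\mathbb E$. Put $c_0=0$ and
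$$X_k=c_k+c_{k-1}^2-2c_kc_{k+1}.$$
Then $\mathbb Ec_1\ge1$. For every polynomial $\phi$ in finitely many coordinates, the time average of $d\phi/d\tau$ is $O(1/p)$. Therefore
$$\mathbb E\sum_kX_k\partial_k\phi=0. \tag{4}$$

Let $\Phi_k=(c_k^2-1)(c_{k+1}-1)$. Direct expansion gives
$$(c_k-1)X_k=\Phi_{k-1}-\Phi_k-c_{k+1}(c_k-1)^2 .$$
With $d_k=\mathbb E[c_{k+1}(c_k-1)^2]\ge0$, identity (4) yields
$$\sum_{k=1}^Md_k=1-\mathbb Ec_1-\mathbb E\Phi_M. \tag{5}$$
The right side is bounded, so $\sum d_k$ converges. By Cauchy–Schwarz, $\mathbb E[c_{k+1}|c_k-1|]\to0$. Hence $\mathbb E\Phi_k=1-\mathbb Ec_k^2+o(1)$, and $q=\lim\mathbb Ec_k^2$ exists by (5).

The identity $\mathbb EX_{k+1}=0$ gives
$$\mathbb Ec_k^2=2\mathbb Ec_{k+2}-\mathbb Ec_{k+1}+o(1).$$
Taking Cesàro means, and using $\mathbb Ec_k\le(\mathbb Ec_k^2)^{1/2}$, we get $q\le\sqrt q$. Thus $\lim\mathbb E\Phi_k\ge0$. Now (5) forces $\mathbb Ec_1=1$ and $d_k=0$ for all $k$. In particular $c_1c_2=c_2$ and $c_2c_3=c_3$ almost surely.

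Apply (4) with $\phi=c_1$ and $\phi=c_1^2$. This gives $\mathbb Ec_2=\frac12$ and $\mathbb Ec_1^2=1$, so $c_1=1$ almost surely. Next, $\phi=(c_1-1)c_2$ gives $\mathbb Ec_2^2=\frac14$. So $c_2=\frac12$ and $c_3=0$ almost surely. But then $\mathbb EX_2=\frac32$, contradicting (4).

This proves the claim. We decrease $\nu$ so that also $\nu\le2^{-16}/B$.

**Step 3: each component becomes positive.** Let $E_j=\sum_{k\le j}\lambda_k^2a_k^2$. Then $E_j(1)=1$ and $\dot E_j=-\Gamma_j+e_j$, where $\int|e_j|\,dt\le4\eta$ and
$$\Gamma_j=4\kappa_j\lambda_j^2a_j^2a_{j+1}\le32\max(a_{j+1},0)\le64/\lambda_j .$$
Put $t_1=1+\lambda_j/256$ and $t_2=4B\lambda_j$, and suppose $t_2\le T$. Then $E_j(t_1)\ge\frac34-4\eta$, while Step 1 gives $E_j(t_2)\le\frac18$. Hence $\int_{t_1}^{t_2}\Gamma_j\,dt\ge\frac12$.

At some time in $[t_1,t_2]$ we therefore have $a_{j+1}\ge(256B\lambda_j)^{-1}$, and so $b_{j+1}\ge\nu$. Also $b_0=1$ initially. Thus, whenever $4B\lambda_j\le T$, we have $b_j\ge\nu$ at some time $t\le4B\lambda_j$.

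**Step 4: it then stays positive.** Otherwise there is an interval $[\tau_1,\tau_2]$ on which $0\le b_j\le\nu$, with $b_j(\tau_1)=\nu$ and $b_j(\tau_2)=0$. By (3), on this interval
$$A(\tau):=\int_{\tau_1}^\tau(2\kappa_jb_{j+1}-1)\le(1-2\theta)\tau+4B\ell .$$
By (2), $(e^Ab_j)'\ge-\eta e^{4B\ell}e^{-\theta\tau}$. Integrating gives $0\ge\nu-\eta e^{4B\ell}/\theta$, which is false for small $\eta$.

**Step 5: earlier times.** The negative part of $a_j$ satisfies $\frac d{dt}a_j^-\le8\lambda_j^{-1}a_j^-+|F_j|$ almost everywhere. For $t\le4B\lambda_j$, Gronwall's inequality gives
$$b_j^-\le4Be^{32B}\eta\le\nu/2$$
if $\eta$ is small. Together with Steps 3 and 4, this closes the bootstrap. ∎

## 3. The potential and the normal form

Fix $s\in(1,2)$ and set
$$\gamma=\tfrac1{30}\min(\theta,2-s),\qquad\alpha=\gamma/2,\qquad\beta=\gamma/4 .$$
Identify $\mathbb Z^2$ with $\mathbb Z[i]$. The circle $\Lambda_j=\{n:|n|^2=2^j\}$ consists of the four points $i^k(1+i)^j$. Put
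$$\Lambda=\bigcup_{j\ge0}\Lambda_j,\qquad\Sigma=\{k+l:\ k,l\in\Lambda,\ k\perp l,\ |k|\ne|l|\}.$$
These sets are disjoint, since a sum of two distinct powers of $2$ is not a power of $2$. We will use the following fact.

**(G)** If $n\in\Lambda_j$ and $n=k+l$ with $k\perp l$ both nonzero, then $j\ge1$ and $\{k,l\}=\{(1\pm i)n/2\}\subset\Lambda_{j-1}$.

Indeed, $|k-l|=|n|$ and $k-l\ne\pm n$, so $k-l=\pm in$.

Define the potential by
$$V_n=\begin{cases}m,&n=0,\\ \sqrt{|n|^4+m^2}-|n|^2,&n\in\Lambda,\\ m|n|^{-\alpha},&n\in\Sigma,\\0,&\text{otherwise.}\end{cases}$$
On $\Lambda$ we have $V_n\le m^2|n|^{-2}$. The set $\Sigma$ has $O(j)$ points with $2^j\le|n|^2<2^{j+1}$. Hence $\|V\|_{\mathcal A^\beta}\le C_sm$.

From now on, sequences $z=(z_n)$ are indexed by $n\ne0$ and satisfy $z_{in}=z_n$. Let $h^\sigma$ be the space of such sequences with norm
$$\|z\|_\sigma^2=\tfrac14\sum|n|^{2\sigma}|z_n|^2.$$
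We identify a real sequence supported on $\Lambda$ with the sequence $(a_j)$ of its values on the $\Lambda_j$. The norm then agrees with that of Section 2.

Write $z^+=z$ and $z^-=\bar z$. Call a map *admissible of order $p_0$* if it preserves the symmetry and has the form
$$R(z)_n=\sum_{p\ge p_0}\ \sum_{e\in\{\pm\}^p}\ \sum_{e_1n_1+\dots+e_pn_p=n}c_{e,n_1,\dots,n_p}\,z_{n_1}^{e_1}\cdots z_{n_p}^{e_p},\qquad|c_{e,n_1,\dots,n_p}|\le C^p.$$
The coefficients may depend continuously on $t$, with a uniform bound. Such a map is real analytic on a small ball of $\ell^1$ and satisfies, componentwise,
$$|R(z)|\le\sum_{p\ge p_0}(2C)^p|z|^{*p}. \tag{6}$$
Admissibility is preserved by composition and by $(R,R')\mapsto DR\cdot R'$. It is also preserved by local inversion of $\mathrm{Id}+R$ when $R$ has order $2$. Indeed, in each operation the intermediate indices are determined by the input indices, so the usual scalar majorant series bound the coefficients.

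**Proposition 5.** Let $m$ be small. There are real numbers $\delta_n=\delta_{in}$ and $\kappa_{kl}=\kappa_{lk}=\kappa_{ik,il}$, an admissible map $R(t,\cdot)$ of order $3$, and a map $\Psi=\Psi_1+\Psi_2$ such that:

1. $|\delta_n|\le m$, $\delta_n=0$ on $\Lambda$, and $\delta_n\ge\frac m2|n|^{-\alpha}$ on $\Sigma$.
2. $|\kappa_{kl}-1|\le\eta$.
3. $\Psi_1(t,\cdot)$ is real-linear with $|\Psi_1(t,z)_n|\asymp_m|z_n|$, and $\Psi_2(t,\cdot)$ is admissible of order $2$.
4. Suppose that $z\in C([t_0,\infty);h^s)$ is uniformly small in $\ell^1$ and solves
$$\dot z=-i\delta z+Q(z)+R(t,z), \tag{7}$$
$$Q(z)_n=\tfrac12\sum_{k+l=n,\ k\perp l}\kappa_{kl}z_kz_l-\sum_{k\perp n}\kappa_{kn}\bar z_kz_{n+k}.$$
Let $v$ be the mean-zero function with Fourier coefficients $\Psi(t,z)$. Then $u=e^{i\varphi}\big((m-\|v\|_{L^2}^2)^{1/2}+v\big)$ solves (1), for a real function $\varphi(t)$ with $\varphi(t_0)=0$.

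*Proof.* The first two steps follow Faou, Gauckler and Lubich [18].

*Removing the zero mode.* Let $r=(m-\|v\|_{L^2}^2)^{1/2}$ and $Z=|r+v|^2(r+v)$. Let $P$ be the projection onto mean-zero functions. For $u=e^{i\varphi}(r+v)$, equation (1) is equivalent to
$$\dot\varphi=-m-r^{-1}\operatorname{Re}\!\int Z,\qquad i\dot v=-\Delta v+V*v+\dot\varphi v+PZ,\qquad\dot r=\operatorname{Im}\!\int Z .$$
The third equation follows from the second, because $\int Z\,\overline{(r+v)}$ is real. The first defines $\varphi$, and gives $\dot\varphi=-2m$ up to terms at least quadratic in $v$. It remains to solve
$$i\dot v=-\Delta v+V*v+m\bar v+\sqrt m\,P(v^2+2|v|^2)+R_0(v),$$
where $R_0$ is admissible of order $3$. The quadratic term is $\partial_{\bar v}H_3$, with $H_3=\sqrt m\int|v|^2(v+\bar v)$.

*Diagonalization.* Put $A_n=|n|^2+V_n$ and $\mu_n=\big(\frac{A_n-m}{A_n+m}\big)^{1/4}=1+O(m)$. The canonical substitution
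$$v_n=\tfrac12(\mu_n+\mu_n^{-1})\zeta_n+\tfrac12(\mu_n-\mu_n^{-1})\bar\zeta_{-n}$$
turns the linear part into $i\dot\zeta_n=\Omega_n\zeta_n$, where $\Omega_n=\sqrt{A_n^2-m^2}$. Set $\delta_n=\Omega_n-|n|^2$. Property 1 follows from the definition of $V$ and from $A_n-m^2/A_n\le\Omega_n\le A_n$.

In the new variables,
$$H_3=\sqrt m\sum_{k+l=n}\kappa_{kl}\zeta_k\zeta_l\bar\zeta_n+\sqrt m\sum_{k+l+n=0}\kappa'_{kl}\zeta_k\zeta_l\zeta_n+\text{c.c.}$$
The coefficients are real, symmetric and rotation invariant, with $\kappa_{kl}=1+O(m)$ and $\kappa'_{kl}=O(m)$ uniformly. This gives property 2.

*Removing nonresonant terms.* A quadratic monomial $c\,\zeta_k^e\zeta_l^{e'}$ in $\dot\zeta_n$ has divisor $d=e\Omega_k+e'\Omega_l-\Omega_n$. Up to an error of at most $3m$, the divisors of $\zeta_k\zeta_l$, $\bar\zeta_k\zeta_{n+k}$ and $\bar\zeta_k\bar\zeta_l$ are respectively
$$-2k\cdot l,\qquad2k\cdot n,\qquad-|k|^2-|l|^2-|n|^2.$$
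So $|d|\ge1$ except for the monomials that occur in $Q$. Define
$$\xi_n=\zeta_n+\sum\frac c{id}\,\zeta_k^e\zeta_l^{e'},$$
summing over all the other monomials. Its local inverse is admissible, and
$$i\dot\xi_n=\Omega_n\xi_n+\sqrt m\Big(\sum_{k+l=n,\ k\perp l}\kappa_{kl}\xi_k\xi_l+2\sum_{k\perp n}\kappa_{kn}\bar\xi_k\xi_{n+k}\Big)+R_1(\xi)_n,$$
with $R_1$ admissible of order $3$.

The equations for $\zeta$ and $\xi$ are equivalent for small $\ell^1$ solutions. To see this, pass to $e^{it\Omega}\zeta$ and $e^{it\Omega}\xi$. Both equations become ordinary differential equations in $\ell^1$, and the change of variables is $C^1$, since its time derivative has bounded coefficients.

Finally, the substitution $\xi_n=\frac i{2\sqrt m}e^{-i|n|^2t}z_n$ gives (7). Composing the substitutions defines $\Psi$ and gives property 3. ∎

Let $a$ be real and finitely supported on $\Lambda$, and put $\kappa_j=\kappa_{n,in}$ for $n\in\Lambda_j$. By (G),
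$$Q(a+w)=K(a)+S(a)+L_aw+Q(w). \tag{8}$$
Here $S(a)$ is the restriction to $\Sigma$ of the first sum in $Q(a)$, and
$$L_aw=(T_a-T_a^*)w-D_a\bar w,\qquad(T_aw)_n=\sum_{k+l=n,\ k\perp l}\kappa_{kl}a_kw_l .$$
The operator $D_a$ is multiplication by $2\kappa_ja_{j+1}$ on $\Lambda_j$, and by zero outside $\Lambda$.

## 4. Proof of Theorem 1

Fix $m$. Let $t_0=1/\varepsilon$ be large, and work on $t\ge t_0$. Constants may depend on $s$ and $m$, but not on $t_0$. Put
$$N=t/t_0\in[1,t],\qquad\rho_n=1+(|n|/N)^s,\qquad[z]=\|\rho z\|_{\ell^2},\qquad[z]_*=\|\rho z\|_{\ell^1}.$$
For $0\le\sigma\le s$ we have $\|z\|_\sigma\le N^\sigma[z]$. Since $s>1$, we also have $\|z\|_{\ell^1}\le CN[z]$. From $\rho_{k+l}\le C(\rho_k+\rho_l)$ and Young's inequality,
$$[z*z']\le C[z]_*[z'],\qquad[z*z']\le CN[z][z']. \tag{9}$$

Define $(\Pi(t)z)_n=\operatorname{Re}z_n$ if $n\in\Lambda$ and $|n|\le t^2$, and zero otherwise. This is an orthogonal projection for the real inner product of every $h^\sigma$. Write $\Pi^\perp=1-\Pi$.

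Let $\mathcal X$ be the set of pairs $(a,w)$ of $1$-Lipschitz maps $[t_0,\infty)\to h^0$ satisfying
$$\Pi a=a,\qquad\Pi w=0,\qquad[a]_*\le t^{-1+\gamma},\qquad[w]\le t^{-2+6\gamma}.$$
It is nonempty and convex. By Arzelà–Ascoli and the compact embedding $h^s\subset\ell^1$, it is compact for locally uniform convergence in $\ell^1$.

Given $(\tilde a,\tilde w)\in\mathcal X$, set
$$\mathcal N=Q(\tilde w)+R(t,\tilde a+\tilde w),\qquad F=\Pi(L_{\tilde a}\tilde w+\mathcal N).$$
We define a new pair $(a,w)$. First we solve forward in time
$$\dot a=\Pi K(a)+F,\qquad a(t_0)=(t_0^{-1},0,0,\dots). \tag{10}$$
Then we solve backward from infinity
$$\dot w=-i\delta w+\Pi^\perp\big(L_aw+K(a)+S(a)+\mathcal N\big),\qquad\Pi w=0,\quad\|w\|_0=o(1/t). \tag{11}$$
Since $\delta a=0$ and $\Pi S(a)=0$, identity (8) shows that a fixed point gives a solution $z=a+w$ of (7).

### 4.1. The forcing

Let $\tilde z=\tilde a+\tilde w$. We have $\|\tilde z\|_{\ell^1}\le Ct^{-1+6\gamma}$. By (9), convolution with $|\tilde z|$ has operator norm at most $Ct^{-1+6\gamma}$ for $[\,\cdot\,]$. Hence (6) gives
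$$[R(t,\tilde z)]\le C\big[|\tilde z|^{*3}\big]\le C[\tilde a]_*^3+Ct^{-2+12\gamma}[\tilde w]\le Ct^{-3+3\gamma}.$$

For fixed $n$, the index $k$ in $Q(\tilde w)_n$ runs over a circle in the first sum and over a line in the second. Each contains at most $Cr$ lattice points with $0<|k|\le r$. So $\sum|k|^{-4/3}\le C$ over either set.

In the first sum we may assume $|k|\le|l|$ by symmetry, and then $\rho_n\le C\rho_l$. In the second, $\rho_n\le\rho_{n+k}$. Cauchy–Schwarz in $k$, followed by summation in $n$, gives
$$[Q(\tilde w)]\le C\|\tilde w\|_{2/3}[\tilde w]\le Ct^{-10/3+12\gamma}.$$
Since $\gamma\le1/60$, we conclude that
$$[\mathcal N]\le Ct^{-3+3\gamma},\qquad[F]\le Ct^{-3+7\gamma}.$$

### 4.2. The forward equation

On bounded intervals, (10) is a finite-dimensional system, and $\Pi a=a$. The term $\Pi K(a)$ preserves $\|a\|_1$, while $\|F\|_1\le Ct_0^{-1}t^{-2+7\gamma}$. The solution is therefore global and unique, with $\|a\|_1\le2/t_0$.

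Let $J$ be the largest integer with $\lambda_J\le t^2$. Then $|a_J|\le Ct_0^{-1}t^{-2}$. The only possibly nonzero component of $\Pi^\perp K(a)$ is $\kappa_Ja_J^2$, at index $J+1$. Thus $\dot a=K(a)+F^*$, where
$$\sup_j|F_j^*|\le Ct^{-3+7\gamma},\qquad\|F^*\|_1\le Ct_0^{-1}t^{-2+7\gamma}.$$
The function $N\mapsto t_0a(t_0N)$ solves the dyadic system with forcing $t_0^2F^*(t_0N)$. Since $7\gamma\le\theta$ and $t_0^{-1+7\gamma}\to0$, Lemma 4 applies for large $t_0$. It gives
$$\big|t_0\|a\|_1-1\big|\le\eta,\qquad-\frac1{4t}\le a_j\le\frac Bt .$$

We claim that
$$\|a(t)\|_\sigma\asymp N^\sigma/t\qquad(1\le\sigma\le s). \tag{12}$$
The indices with $\lambda_j\le N/(4B)$ contribute at most $1/(8t_0^2)$ to $\|a\|_1^2$. The others therefore contribute at least $1/(2t_0^2)$. This proves the lower bound.

For the upper bound, let $Y=\|a\|_s^2$. By (10),
$$\dot Y\le C\sum_j\lambda_j^{2s}a_j^2|a_{j+1}|+2Y^{1/2}\|F\|_s .$$
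The terms with $\lambda_j\le MN$ sum to at most $C_MN^{2s}t^{-3}$. For the other terms, $|a_{j+1}|\le2/(Mt)$. Also $\|F\|_s\le CN^st^{-2}$. Choosing $M$ large in terms of $s$, we obtain
$$\dot Y\le\frac{s-1}tY+CN^{2s}t^{-3},\qquad Y(t_0)=t_0^{-2}.$$
Hence $Y\le CN^{2s}t^{-2}$. Interpolation with $\sigma=1$ proves (12).

In particular $\rho_n|a_n|\le C/t$. Since $a$ has $O(\log t)$ nonzero components,
$$[a]_*\le C\frac{\log t}t\le t^{-1+\gamma}.$$
It follows that
$$[\dot a]\le Ct^{-2+2\gamma},\qquad[\Pi^\perp K(a)]\le C|a_J|[a]_*\le Ct^{-3+\gamma}.$$

### 4.3. The backward equation

We first remove $S(a)$. It is supported in $\Sigma\cap\{|n|\le2t^2\}$, where $\delta_n^{-1}\le Ct^\gamma$. Define $g=S(a)/(i\delta)$ on $\Sigma$, and $g=0$ elsewhere. Then
$$[g]\le Ct^{-2+3\gamma},\qquad[\dot g]+[L_ag]\le Ct^{-3+4\gamma}.$$
For $y=w-g$, equation (11) becomes
$$\dot y=-i\delta y+\Pi^\perp L_ay+G,\qquad G=\Pi^\perp\big(L_ag+K(a)+\mathcal N\big)-\dot g.$$
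Here $\Pi G=0$ and $[G]\le Ct^{-3+4\gamma}$.

Every solution with $\Pi y=0$ satisfies, almost everywhere,
$$\frac d{dt}\|y\|_0\ge-\frac1t\|y\|_0-\|G\|_0,\qquad\Big|\frac d{dt}\|y\|_s\Big|\le CN^s[a]_*\|y\|_0+\|G\|_s . \tag{13}$$

To prove this, note that $\Pi^\perp$ drops out of the energy identities, and that $-i\delta+T_a-T_a^*$ is skew-adjoint on $h^0$. On the support of $D_a$, the sequence $y$ is purely imaginary, so $-D_a\bar y=D_ay$. Since $D_a\ge-1/t$, the first inequality follows.

For the second, if $k\perp l$ then $s\le2$ gives
$$0\le|k+l|^s-|l|^s\le|k|^s .$$
Thus the commutators of $|n|^s$ with $T_a$ and $T_a^*$ are bounded on $h^0$, with norm at most $C\sum|k|^s|a_k|\le CN^s[a]_*$. The same bound holds for $|n|^sD_a$. This proves (13).

For $T>t_0$, solve the linear equation backward from $y^T(T)=0$, and extend $y^T$ by zero. Its coefficients are locally bounded operators on $h^s$. If $n\in\Lambda$ and $|n|\le t^2$, then $\operatorname{Re}y_n^T$ is constant on $[t,T]$, hence zero. So $\Pi y^T=0$.

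The first inequality in (13) gives
$$\|y^T(t)\|_0\le\frac1t\int_t^\infty t'\|G(t')\|_0\,dt'\le Ct^{-2+4\gamma}.$$
Since $s+5\gamma<2$, the second gives
$$\|y^T(t)\|_s\le C\int_t^\infty(t'/t_0)^s\,t'^{-3+5\gamma}\,dt'\le CN^st^{-2+5\gamma}.$$

The difference $y^{T'}-y^T$ solves the same equation with source $G\mathbf 1_{[T,T']}$. Hence $y^T$ converges locally uniformly in $h^0$ to a solution $y$ with the same bounds. Its derivative is locally bounded in $h^s$, so $y$ is continuous in $h^s$. The first inequality in (13) also gives uniqueness among solutions with $\Pi y=0$ and $\|y\|_0=o(1/t)$.

Thus (11) has a unique solution, and for large $t_0$,
$$[w]\le Ct^{-2+5\gamma}\le t^{-2+6\gamma}.$$

### 4.4. Conclusion

The equations give $\|\dot a\|_0,\|\dot w\|_0\le1$ for large $t_0$. Hence $(\tilde a,\tilde w)\mapsto(a,w)$ maps $\mathcal X$ into itself.

This map is continuous. If the inputs converge, then $\mathcal N$ and $F$ converge locally uniformly in $\ell^1$. Every limit point of the outputs in the compact set $\mathcal X$ solves the limiting problems (10) and (11), whose solutions are unique.

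The Schauder–Tychonoff theorem gives a fixed point. Then $z=a+w\in C([t_0,\infty);h^s)$ solves (7) and is uniformly small in $\ell^1$. Proposition 5 gives a solution $u$ of (1), continuous in $H^s$. By (6) and (9),
$$[\Psi_2(t,z)]\le Ct^{-2+7\gamma}.$$
So $w$ and $\Psi_2$ contribute at most $CN^\sigma t^{-2+7\gamma}$ to the $\dot H^\sigma$ norm. For large $t_0$ this is negligible compared with (12). Therefore
$$\|u(t)\|_{\dot H^\sigma}\asymp N^\sigma/t=\varepsilon(\varepsilon t)^{\sigma-1}\qquad(t\ge t_0,\ 1\le\sigma\le s).$$
Since $\varphi(t_0)=0$, we also have $\|u(t_0)-\sqrt m\|_{H^s}\le C\varepsilon$. Translating time by $t_0$ proves Theorem 1. ∎

## 5. Density and optimality

*Proof of Corollary 2.* Let $u$ solve (1), and let $k\in\mathbb Z^2$ and $q\in\mathbb N$. The function
$$q\,e^{ik\cdot x-i|k|^2t}\,u\big(q^2t,q(x-2kt)\big)$$
has Fourier support in $k+q\mathbb Z^2$. It solves (1) for any potential whose coefficient at $k+qn$ is $q^2V_n$ for all $n$, whatever its other coefficients are. Its Sobolev norms are comparable to those of $u(q^2t)$.

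Let $W$ be a real even trigonometric polynomial, and put $C_p=(4^p,0)+4^{p+1}\mathbb Z^2$. The cosets $\pm C_p$ are pairwise disjoint. For $p\ge p_0$ with $p_0$ large, they avoid the spectrum of $W$.

On each $C_p$, $p\ge p_0$, place a rescaled potential from Theorem 1 with parameters $s_p$ and $m_p$, and extend evenly to $-C_p$. Take $s_p=s$ for the first assertion and $s_p\uparrow2$ for the second. Choose $m_p$ so small that this piece has norm at most $2^{-p}$, in $\mathcal A^{\beta(s)}$ or $\mathcal A^0$ respectively. By decreasing $m_p$ and then $\varepsilon$, we also make the rescaled datum smaller than $2^{-p}$ in $H^{s_p}$.

The sum of $W$ and these pieces has the required property, and lies within $2^{1-p_0}$ of $W$. Trigonometric polynomials are dense, so the corollary follows. ∎

*Proof of Proposition 3.* We use two standard facts from Bourgain's local theory [1, 2], with $b>1/2$ close to $1/2$.

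- For dyadic $M$ and every $\varepsilon>0$, $\|P_Mf\|_{L^4_{t,x}}\lesssim M^\varepsilon\|f\|_{X^{0,b}}$.
- There is $\tau>0$, depending on the $H^1$ bound, such that $u|_{[t-\tau,t+\tau]}$ has an extension $f$ with $\|f\|_{X^{\sigma,b}}\lesssim\|u(t)\|_{H^\sigma}$ for $1\le\sigma\le s$.

Convolution with $V$ is bounded on every $X^{\sigma,b}$, so it affects only the size of $\tau$.

Take a nonzero smooth $\chi\ge0$ supported in $(0,\tau)$, and put
$$Y(t)=\int\chi(t'-t)\|u(t')\|_{H^s}^2\,dt'\asymp\|u(t)\|_{H^s}^2 .$$
The linear terms of (1) do not contribute to $\dot Y$. Symmetrizing the cubic term gives
$$|\dot Y|\lesssim\sum_{n_1-n_2+n_3-n_4=0}\int|\psi|\,|\hat\chi(\omega_0)|\prod_{j=1}^4|\hat f(\omega_j,n_j)|\,d\omega_1\cdots d\omega_4,$$
where $\psi=\sum(-1)^j\langle n_j\rangle^{2s}$ and $\omega_0=\sum(-1)^j\omega_j$.

Let $M$ and $L$ be the largest and third largest dyadic frequencies. The second largest is comparable to $M$. With $\Phi=\sum(-1)^j|n_j|^2$,
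$$|\psi|\lesssim M^{2s-1}\big(L+|\Phi|^{1/2}\big).$$
Indeed, if the two largest frequencies carry opposite signs, this follows from the mean value theorem. Otherwise, either $L\gtrsim M$ or $|\Phi|\gtrsim M^2$. Moreover,
$$|\Phi|^{1/2}\le|\omega_0|^{1/2}+\sum_j\big|\omega_j+|n_j|^2\big|^{1/2}.$$

For the terms containing $L$ or $|\omega_0|^{1/2}$, put all four factors in $L^4$. For a term containing a modulation weight, put that factor in $L^2$. Put a different factor, chosen among the two of lowest frequency, in $L^\infty$; Bernstein's inequality bounds it by $\|f\|_{X^{1,b}}$. Put the remaining two in $L^4$. Summing over dyadic frequencies gives
$$|\dot Y|\lesssim\|u(t)\|_{H^{s-1/2+\varepsilon}}^2\|u(t)\|_{H^1}^2\lesssim Y^{1-\frac{1/2-\varepsilon}{s-1}}.$$
The last step interpolates between $H^1$ and $H^s$, and uses $s\ge3/2$. Integrating, $\|u(t)\|_{H^s}\lesssim(1+t)^{(s-1)/(1-2\varepsilon)}$. ∎
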